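\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[all]{xy}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\title[Infinite delooping and the units of the sphere]{Infinite delooping and the units of the sphere spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{THM}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{nota}[thm]{Notation}

\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\zed}{\mathbb{Z}}
\newcommand{\rat}{\mathbb{Q}}
\newcommand{\field}{\mathbb{F}}
\newcommand{\cala}{\mathscr{A}}
\newcommand{\sph}{\mathbb{S}}
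\newcommand{\SK}{\mathbb{S}_{K(1)}}
\newcommand{\slone}{\mathrm{sl}_1}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\fib}{\mathrm{fib}}
\DeclareMathOperator*{\tcof}{tcof}
\DeclareMathOperator*{\hocolim}{hocolim}

\begin{document}

\begin{abstract}
The Segal conjecture is used as a tool for infinite delooping. A map from an infinite loop space to the infinite loop space of a $p$-completed finite spectrum is shown to be an infinite loop map as soon as it commutes with transfers, and its delooping is then unique. Moreover, the $p$-completion of a finite spectrum $X$ is a functor of the pointed space $\Omega^\infty X$, with no connectivity hypothesis.

The main application is to the spectrum of units of the sphere, which classifies stable spherical fibrations. A logarithm from this spectrum to the $p$-complete sphere is constructed. At every prime, it identifies the multiplicative cokernel of $J$ with the additive one, as spectra. At odd primes, the units are therefore the wedge of the image of $J$ and the additive cokernel of $J$; at the prime two, their $1$-connected cover is given by an explicit pullback.
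\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a spectrum. The problem of infinite delooping is to decide how much of $X$ can be retrieved from the space $\Omega^\infty X$, possibly supplemented by operations defined up to homotopy. For connective $X$, Miller \cite{Miller} constructed a spectral sequence that starts from the Dyer-Lashof action on $H_*(\Omega^\infty X)$ and converges to $H_*(X)$. Powell \cite{Powell} studied an algebraic counterpart in which, following Kuhn and McCarty \cite{KMcC}, the infinite loop space is modelled by derived functors of destabilization of modules over the Steenrod algebra $\cala$.

There are two known obstacles. The first is connectivity: Powell observes that his model vanishes on $\Sigma^{-2}\cala^*$, just as $\Omega^\infty$ vanishes on an Eilenberg-MacLane spectrum in negative degree. The second is that operations up to homotopy do not suffice. Kraines and Lada \cite{KL} used Miller's spectral sequence to disprove the transfer conjecture, which predicted that a representable functor with transfers for finite coverings extends to a cohomology theory.

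It is shown here that the first obstacle is absent for finite spectra, and that transfers do suffice to deloop maps into them. This is applied to a classical delooping problem, that of the space $SF$ of degree one stable self-equivalences of the sphere.

Fix a prime $p$. Write $\sph$ for the $p$-complete sphere spectrum and $\SK$ for its $K(1)$-localization. The space $SF$, completed at $p$, is $\Omega^\infty \slone\sph$, where $\slone$ denotes the connected cover of the spectrum of units. Sullivan split $SF$ as the product of the image of $J$ and the cokernel of $J$; for odd $p$, this is a splitting of infinite loop spaces \cite[V.4, VIII.4]{May}. The first factor is described by $K$-theory. The second has two infinite deloopings, one additive and one multiplicative:
\[
c^+ := \tau_{\geq 2}\,\fib(\sph \rightarrow \SK),
\qquad
c^\times := \tau_{\geq 2}\,\fib(\slone\sph \rightarrow \slone\SK).
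\]
Since their underlying spaces agree, these spectra have the same $K(n)$-localizations, by the work of Bousfield \cite{Bousfield} and Kuhn \cite{Kuhn}; this is the source of Rezk's logarithms \cite{Rezk}. They also have the same Postnikov sections in stable ranges (cf.\ \cite[Section 5]{MS}). More recently, Carmeli \cite{Carmeli1,Carmeli2} studied maps into the units of $\sph$ and found that, for a large class of sources, these depend only on height one information. The author knows of no earlier identification of the spectrum $c^\times$ itself.

For a finite $p$-group $G$, the Segal conjecture identifies $\sph^0(BG)$ with the $p$-adic Burnside ring, whose elements are determined by their marks $\phi_H$, for $H \leq G$. Write $d(H)$ for the minimal number of generators of $H$ and $\mu$ for the Möbius function of the subgroup lattice. Let $\ell_1 : \slone\SK \rightarrow \SK$ be Rezk's $K(1)$-local logarithm. Let $\epsilon \in \pi_0\SK$ be zero if $p$ is odd and the unique element of order two if $p=2$. The main result is the following:

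\begin{THM}
\label{THM:units}
Let $p$ be any prime.
\begin{enumerate}
\item
Up to homotopy, there is a unique map of spectra $\ell : \slone\sph \rightarrow \sph$ such that, for all finite $p$-groups $H \leq G$ and $x \in [BG,SF]$,
\begin{equation}
\label{eqn:formula}
\phi_H(\ell x) = \prod_{i \geq d(H)-1}(1-p^i) \cdot \sum_{K \leq H} \frac{\mu(K,H)}{[H:K]} \log \phi_K(x).
\end{equation}
\item
The map $\ell$ restricts to an equivalence of spectra $c^\times \simeq c^+$.
\item
There is a homotopy commutative square
\[
\xymatrix{
\slone\sph \ar[r]^{\ell} \ar[d] & \sph \ar[d] \\
\slone\SK \ar[r]_{\epsilon\cdot\ell_1} & \SK,
}
\]
and the map from $\slone\sph$ to the homotopy pullback is an isomorphism on $\pi_n$ for $n \geq 2$.
\item
If $p$ is odd, then $\slone\sph \simeq \tau_{\geq 1}\SK \vee c^+$.
\end{enumerate}
\end{THM}

Thus, above degree one, the units of the sphere are built from the additive sphere spectrum and $K(1)$-local data alone. For odd $p$, this gives the homology of $\slone\sph$, which is the abutment of Miller's spectral sequence for $SF$ (see Section \ref{subsect:cohomology}). Formula (\ref{eqn:formula}) was suggested by letting the height tend to infinity in Rezk's formula for Morava $E$-theory \cite{Rezk}.

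The logarithm is first constructed as a map of spaces. It is then delooped by the following general result:

\begin{THM}
\label{THM:transfer}
Let $X$ be any spectrum and $Y$ the $p$-completion of a finite spectrum. Then
\[
\Omega^\infty : [X,Y] \rightarrow [\Omega^\infty X, \Omega^\infty Y]
\]
is injective, and its image consists of the maps that commute with the transfers of all finite coverings.
\end{THM}

For targets related to $K$-theory, criteria of this type are due to Madsen, Snaith and Tornehave \cite{MST}. The mechanism here is different. The Segal conjecture implies that a $p$-complete $1$-sphere splits off the dual of $\mathbb{C}P^\infty_+$ (see Ravenel \cite{Ravenel}). Hence the delooping $\Omega^\infty\Sigma Y$ is a retract of $\Map(\mathbb{C}P^\infty,\Omega^\infty Y)$, and the latter depends only on the \emph{space} $\Omega^\infty Y$. A refinement of this observation gives an analogue of the Bousfield-Kuhn functors at infinite height:

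\begin{THM}
\label{THM:functor}
There is a functor $\Phi$ from pointed spaces to spectra such that
\begin{enumerate}
\item
$\Phi\Omega^\infty X \simeq X^\wedge_p$, naturally in the finite spectrum $X$;
\item
$\Phi$ inverts every map that is an isomorphism on $\pi_n$ for all large $n$.
\end{enumerate}
In particular, if $X$ and $X'$ are finite spectra such that the spaces $\Omega^\infty X$ and $\Omega^\infty X'$ have equivalent $n$-connected covers for some $n$, then $X^\wedge_p \simeq (X')^\wedge_p$.
\end{THM}

For suspension spectra of finite complexes, and without passing to covers, Bruner, Cohen and McGibbon \cite{BCM} proved that the infinite loop space determines the stable homotopy type. In Theorem \ref{THM:functor}, all the cells of $X$ may lie in negative dimensions.

Theorems \ref{THM:transfer} and \ref{THM:functor} are proved in Sections \ref{sect:maps} and \ref{sect:functor}. Theorem \ref{THM:units} is proved in Sections \ref{sect:log} and \ref{sect:cokJ}, which do not depend on Section \ref{sect:functor}.

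\section{Preliminaries}

\subsection{Recollections on $p$-complete cohomology theories}

\begin{nota}
Denote by
\begin{enumerate}
\item
$S$ the uncompleted sphere spectrum and $\pi^*$ stable cohomotopy;
\item
$E^*$ and $\tilde{E}^*$ the unreduced and reduced cohomology theories of a spectrum $E$;
\item
$\tau_{\geq a}$ and $\tau_{[a,b]}$ the Postnikov truncations that retain the indicated homotopy groups.
\end{enumerate}
A \emph{$p$-adic equivalence} of spectra is an isomorphism on mod $p$ homotopy groups. A $p$-complete spectrum is of \emph{finite type} if its homotopy groups are finitely generated $\zed_p$-modules.
\end{nota}

\begin{lem}
\label{lem:compact}
Let $Y$ be $p$-complete and of finite type. Then $[E,Y]$ is a profinite group, naturally in the spectrum $E$, and $[\hocolim_m E_m,Y] \cong \lim_m [E_m,Y]$ for any sequence of spectra $E_m$.
\end{lem}

\begin{proof}
The group $[E,Y]$ is profinite for finite $E$, and the higher derived limits of a cofiltered system of profinite groups vanish. Hence, in general, $[E,Y]$ is the limit of the corresponding groups for the finite subspectra of $E$. The same vanishing then gives the second statement.
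\end{proof}

\begin{defn}
A space $Z$ is \emph{approximable} if there is a sequence of finite groups $\Gamma_m$ and a mod $p$ homology equivalence $\hocolim_m B\Gamma_m \rightarrow Z$.
\end{defn}

\begin{exam}
\label{exam:BPQ}
A finite covering of $B$ has a class in $\pi^0(B)$, namely the transfer of $1$. Let $e_m \in \pi^0(B\Sigma_m)$ be the class of the universal $m$-fold covering. By the Barratt-Priddy-Quillen theorem \cite{BP}, the classes $e_m-m+k$ define a homology equivalence from $\hocolim_m B\Sigma_m$ to the degree $k$ component of $\Omega^\infty S$. Hence $SF$ is approximable. So is $(SF^n)_{h\Sigma_n}$, by using the groups $\Sigma_m \wr \Sigma_n$.
\end{exam}

\begin{lem}
\label{lem:detect}
Let $Z$ be approximable and let $Y$, $Y'$ be $p$-complete and of finite type.
\begin{enumerate}
\item
A class in $Y^0(Z)$ is zero if it vanishes on every map $BG \rightarrow Z$ with $G$ a finite $p$-group.
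\item
If a map $Y \rightarrow Y'$ induces a bijection $Y^0(BG) \rightarrow (Y')^0(BG)$ for all finite $p$-groups $G$, then it induces a bijection $Y^0(Z) \rightarrow (Y')^0(Z)$.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma \ref{lem:compact}, $Y^0(Z) \cong \lim_m Y^0(B\Gamma_m)$. If $P$ is a Sylow $p$-subgroup of $\Gamma_m$, the transfer shows that $\Sigma^\infty BP_+ \rightarrow \Sigma^\infty (B\Gamma_m)_+$ has a $p$-local section.
\end{proof}

\subsection{Burnside rings}
\label{subsect:burnside}

From now on, $G$ denotes a finite $p$-group and $A(G)$ its Burnside ring tensored with $\zed_p$ (see \cite{tD}). The classes $[M]$ of finite $G$-sets are dense in $A(G)$. The marks are the ring homomorphisms $\phi_H : A(G) \rightarrow \zed_p$ given by $\phi_H[M]=|M^H|$. They embed $A(G)$ as a compact open subring of a product of copies of $\zed_p$, one for each conjugacy class of subgroups, and they satisfy $\phi_H \equiv \phi_1 \pmod p$.

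The Segal conjecture, proved by Carlsson \cite{Carlsson}, gives a natural isomorphism $A(G) \cong \sph^0(BG)$. Thus
\[
U(G) := (\slone\sph)^0(BG) = [BG,SF] \cong \{ x \in A(G) \mid \phi_1(x)=1 \}.
\]
The set $U(G)$ is the limit of the finite sets of homotopy classes of maps from the skeleta of $BG$ to $SF$. By compactness, the resulting topology is the $p$-adic one. The same holds for the augmentation ideal of $A(G)$. Hence operations between these sets that are induced by maps of spaces, or by transfers, are continuous.

\begin{lem}
\label{lem:marks}
For $G' \leq G$, the transfers $\tr : A(G') \rightarrow A(G)$ and $N : U(G') \rightarrow U(G)$ of the spectra $\sph$ and $\slone\sph$ satisfy
\[
\phi_H(\tr\, y) = \sum_{gG' \in (G/G')^H} \phi_{g^{-1}Hg}(y),
\qquad
\phi_H(Ny) = \prod_{HgG' \in H\backslash G/G'} \phi_{g^{-1}Hg \cap G'}(y).
\]
\end{lem}

\begin{proof}
The map from the groupoid of finite sets to $\Omega^\infty\sph$ respects both $E_\infty$-structures. On the class of a $G'$-set, the additive and multiplicative transfers are therefore induction and coinduction, for which the formulae are standard. The first formula extends by linearity. The second extends by multiplicativity to the quotients $[M]/|M|$ with $|M|$ prime to $p$, and these are dense in $U(G')$.
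\end{proof}

\subsection{The Segal conjecture for tori}

Let $T=(S^1)^r$ and let $V \cong (\zed/p)^r$ be its subgroup of elements of order dividing $p$. For $W \leq V$, set
\[
D(W) := \sph^{h(T/W)} = F(B(T/W)_+,\sph),
\]
the action on $\sph$ being trivial. Inflation makes $D$ a contravariant diagram on the poset of subgroups of $V$. The following is a form of known results (cf.\ \cite{Ravenel,Feshbach}).

\begin{prop}
\label{prop:tori}
There are $p$-complete spectra $E_W$ and maps $E_W \rightarrow D(W)$, for $W \leq V$, such that
\begin{enumerate}
\item
$\bigvee_{W' \geq W} E_{W'} \rightarrow D(W)$ is an equivalence for each $W$;
\item
the norm $\Sigma^r S_{hT} \rightarrow D(0)$ factors through a $p$-adic equivalence $\Sigma^r S_{hT} \rightarrow E_0$.
\end{enumerate}
\end{prop}

\begin{proof}
Consider the composites of norm and inflation
\[
S_{h(V/W')} \rightarrow \sph^{h(V/W')} \rightarrow \sph^{h(V/W)}, \qquad W \leq W' \leq V.
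\]
By the tom Dieck splitting and the Segal conjecture for $V/W$ \cite{AGM,Carlsson}, their sum over $W'$ is a $p$-adic equivalence. These maps are equivariant for the residual action of $T/V$. Taking homotopy fixed points gives (1), with $E_W := \big((S_{h(V/W)})^\wedge_p\big)^{h(T/V)}$.

By transitivity of norms, (2) follows if
\[
\Sigma^r M_{hT} \rightarrow (M_{hV})^{h(T/V)}
\]
is a $p$-adic equivalence for each bounded-below spectrum $M$ with $T$-action. For $r=1$, this is equivalent to the statement that $M^{tT} \rightarrow (M^{tV})^{h(T/V)}$ is a $p$-adic equivalence, which is \cite[Lemma II.4.2]{NS}. The general case follows by treating one circle at a time, since homotopy orbits preserve bounded-below spectra and homotopy fixed points preserve $p$-adic equivalences.
\end{proof}

\begin{nota}
Let $t_r \in \pi^{-r}(BT)$ be the restriction of the norm $\Sigma^r S_{hT} \rightarrow S^{hT}$ to the bottom cell $S^r$.
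\end{nota}

\begin{cor}
\label{cor:retraction}
Let $Y$ be the $p$-completion of a finite spectrum. For a pointed space $Z$, the external product
\[
-\times t_r : \tilde{Y}^r(Z) \rightarrow \tilde{Y}^0(Z \wedge BT_+)
\]
has a retraction $\rho_r$ that is natural in $Z$.
\end{cor}

\begin{proof}
The bottom cell splits off $\Sigma^r S_{hT} = \Sigma^r\Sigma^\infty BT_+$. By Proposition \ref{prop:tori}, the map $t_r : \Sigma^r\sph \rightarrow D(0)$ therefore has a retraction. Write $Y = Y_0 \wedge \sph$ with $Y_0$ finite. Then $F(BT_+,Y) \simeq Y_0 \wedge D(0)$, and it suffices to smash the retraction with $Y_0$.
\end{proof}

\section{Delooping maps into finite spectra}
\label{sect:maps}

In this section, $X$ is an arbitrary spectrum and $Y$ is the $p$-completion of a finite spectrum. A map $f : \Omega^\infty X \rightarrow \Omega^\infty Y$ is identified with the natural operation $X^0(B) \rightarrow Y^0(B)$ that it induces. It \emph{commutes with transfers} if $f \circ \tr = \tr \circ f$ for every finite covering. The case of trivial coverings shows that $f$ is then additive.

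\subsection{The transfer criterion}

The following contains Theorem \ref{THM:transfer}.

\begin{thm}
\label{thm:criterion}
For $f : \Omega^\infty X \rightarrow \Omega^\infty Y$, the following conditions are equivalent:
\begin{enumerate}
\item
$f \simeq \Omega^\infty g$ for a map of spectra $g : X \rightarrow Y$;
\item
$f$ commutes with transfers;
\item
$f(ax)=af(x)$ for all spaces $B$ and all $a \in \pi^0(B)$, $x \in X^0(B)$.
\end{enumerate}
Moreover, $g$ is unique up to homotopy.
\end{thm}

\begin{proof}
The implication (1)$\Rightarrow$(2) is clear.

Assume (2). Multiplication by the class of a finite covering is pullback followed by transfer. Hence the identity in (3) holds when $a$ is an integral linear combination of such classes. In the universal case, $f(ax)-af(x)$ is an element of $Y^0(\Omega^\infty S \times \Omega^\infty X)$. It vanishes on $B\Sigma_m \times \Omega^\infty X$ for each of the maps $e_m-m+k$ of Example \ref{exam:BPQ}, so it is zero by Lemma \ref{lem:compact}. This proves (3).

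Write $X_r := \Omega^\infty\Sigma^r X$. Since $X \simeq \hocolim_r \Sigma^{-r}\Sigma^\infty X_r$, Lemma \ref{lem:compact} gives
\begin{equation}
\label{eqn:limit}
[X,Y] \cong \lim_r \tilde{Y}^r(X_r).
\end{equation}
Here $\tilde{Y}^r(X_r)$ is the profinite group of natural operations $\tilde{X}^r \rightarrow \tilde{Y}^r$ on pointed spaces, and the transition maps are given by looping.

Assume (3). Taking $a=0$ shows that $f$ is pointed. Define an operation $f_r \in \tilde{Y}^r(X_r)$ by
\[
f_r(z) := \rho_r f(z \times t_r), \qquad z \in \tilde{X}^r(Z).
\]
Let $\iota_r \in \tilde{\pi}^r(S^r)$ be the fundamental class, so that $\iota_r \times t_r$ is a cohomotopy class of degree zero. The cohomology of a smash product injects in that of the cartesian product, so (3) applies to external products. For $x \in \tilde{X}^0(Z)$, it gives
\[
f_r(x \times \iota_r) = \rho_r f(x \times \iota_r \times t_r) = \rho_r\big(f(x) \times \iota_r \times t_r\big) = f(x) \times \iota_r.
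\]
Thus $\Omega^r f_r \simeq f$. The preimages of $f$ in the groups $\tilde{Y}^r(X_r)$ therefore form an inverse system of non-empty compact Hausdorff spaces. Its limit is non-empty, which proves (1), by (\ref{eqn:limit}).

For uniqueness, suppose that $\Omega^\infty g$ is null. For $z \in \tilde{X}^r(Z)$, one has
\[
g(z) = \rho_r\big(g(z) \times t_r\big) = \rho_r\, g(z \times t_r) = 0,
\]
because $z \times t_r$ has degree zero. Hence $g$ is null, by (\ref{eqn:limit}).
\end{proof}

\subsection{First consequences}

The following is an analogue for spaces of Freyd's generating hypothesis \cite{Freyd}.

\begin{cor}
A map $g$ between finite spectra is null if $\Omega^\infty g$ is null.
\end{cor}

\begin{proof}
The group of maps between two finite spectra is finitely generated, so it injects in the product of its $p$-completions.
\end{proof}

The next result shows that the analogue of Miller's spectral sequence in $Y$-cohomology is concentrated on its edge at the $E_2$-page. Write $Q=\Omega^\infty\Sigma^\infty$.

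\begin{cor}
The complex obtained from the bar resolution of $X$ by suspension spectra,
\[
0 \rightarrow Y^*(X) \rightarrow \tilde{Y}^*(\Omega^\infty X) \rightarrow \tilde{Y}^*(Q\Omega^\infty X) \rightarrow \tilde{Y}^*(QQ\Omega^\infty X) \rightarrow \ldots,
\]
is exact.
\end{cor}

\begin{proof}
Set $X(0):=X$ and let $X(s+1)$ be the fibre of the counit $P_s := \Sigma^\infty\Omega^\infty X(s) \rightarrow X(s)$. The counit is injective in $Y$-cohomology, by Theorem \ref{thm:criterion} applied to all shifts of $Y$. Hence there are short exact sequences
\[
0 \rightarrow Y^*(X(s)) \rightarrow Y^*(P_s) \rightarrow Y^*(X(s+1)) \rightarrow 0,
\]
and $Y^*(P_\bullet)$ resolves $Y^*(X)$. Both $P_\bullet$ and the bar resolution are complexes of suspension spectra in the homotopy category that resolve $X$ after applying $[\Sigma^\infty Z,-]$, for any $Z$. They are therefore chain homotopy equivalent.
\end{proof}

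\section{An infinite delooping functor}
\label{sect:functor}

This section proves Theorem \ref{THM:functor}. All functors, colimits and group actions are understood in the $\infty$-categorical sense.

\subsection{Delooping in a range}

Fix $m \geq 1$, set $\tau := \tau_{[2m,4m-2]}$ and take the torus $T$ to have rank $r=3m$. By the Freudenthal theorem, $\Omega^\infty$ is an equivalence between spectra and pointed spaces whose homotopy groups lie in degrees $[2m,4m-2]$ (cf.\ \cite[Section 5.1]{MS}). Hence there is a functor $\Pi$ from pointed spaces to spectra such that $\Pi\Omega^\infty \simeq \tau$.

For a contravariant diagram of spectra $F$ on the poset of subgroups of $V$, let $\tcof F$ be the cofibre of $\hocolim_{W \neq 0} F(W) \rightarrow F(0)$. The topological abelian group $BT$ acts compatibly on the spaces $B(T/W)$ by translation.

\begin{defn}
For a pointed space $Z$, set
\[
\Phi_m(Z) := \Sigma^{-r}\Big( \tcof_W \ \Pi\,\Map\big(B(T/W),Z\big) \Big)_{hBT}.
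\]
\end{defn}

\begin{prop}
\label{prop:range}
For $X$ a finite spectrum, there is a natural map
\[
\tau_{\geq -m}X \rightarrow \Phi_m(\Omega^\infty X^\wedge_p).
\]
If $\pi_nX=0$ for $n<-m$, it is an isomorphism on mod $p$ homotopy groups in degrees $\leq m-2$.
\end{prop}

\begin{proof}
Since $X$ is finite, $\Pi\,\Map(B(T/W),\Omega^\infty X^\wedge_p) \simeq \tau(X \wedge D(W))$. Set $E := \tcof D$. There is a natural, $BT$-equivariant comparison map
\begin{equation}
\label{eqn:compare}
\tcof\, \tau(X \wedge D) \rightarrow \tau(X \wedge E).
\end{equation}
To see that it is an equivalence, the action may be forgotten. By Proposition \ref{prop:tori}, $D$ is a finite sum of diagrams indexed by the subgroups $W'$. The summand for $W'$ is constant with value $E_{W'}$ on $\{W \leq W'\}$ and is zero elsewhere. For a diagram of this shape, $\tcof$ is zero if $W' \neq 0$ and is the given value if $W'=0$. The functor $\tau(X \wedge -)$ preserves both finite sums and this shape. Hence (\ref{eqn:compare}) is an equivalence, and $E \simeq E_0$.

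The norm is natural for self-equivalences of $BT$, so it is $BT$-equivariant. Its source is the colimit over $BT$ of an equivariant local system with fibre $S^r$, that is, the free $BT$-spectrum on $S^r$. Proposition \ref{prop:tori} thus gives an equivariant $p$-adic equivalence $BT_+ \wedge S^r \rightarrow E$. It follows that $E \simeq \tau_{\geq r}E$ and that the composite
\[
\Sigma^r X \rightarrow X \wedge E \rightarrow (X \wedge E)_{hBT}
\]
is a $p$-adic equivalence.

The required map is the $r$-fold desuspension of the composite
\[
\tau_{\geq 2m}\Sigma^r X \rightarrow \tau(X \wedge E) \rightarrow \big(\tau(X \wedge E)\big)_{hBT}.
\]
Suppose that $\pi_nX=0$ for $n<-m$. Then $X \wedge E$ has no homotopy below degree $2m$, so there is a map $X \wedge E \rightarrow \tau(X \wedge E)$ whose fibre has no homotopy below degree $4m-1$. Homotopy orbits preserve this connectivity, and the result follows.
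\end{proof}

\subsection{Passage to the limit}

\begin{proof}[Proof of Theorem \ref{THM:functor}]
Choose a non-principal ultrafilter $\mathscr{U}$ on the positive integers. For spectra $F_m$, write $\prod_{\mathscr{U}} F_m := \hocolim_{I \in \mathscr{U}} \prod_{m \in I} F_m$. The mod $p$ homotopy groups of this spectrum are the ultraproducts of those of the $F_m$. For a pointed space $Z$, let $\widehat{Z}$ be the $p$-completion of its $1$-connected cover, and define
\[
\Phi(Z) := \Big( \prod\nolimits_{\mathscr{U}} \Phi_m(\widehat{Z}) \Big)^\wedge_p.
\]
A map that is an isomorphism on all sufficiently high homotopy groups retains this property after applying $\widehat{(-)}$. It also retains it after applying $\Map(B,-)$, with a bound independent of $B$. It is therefore inverted by $\Phi_m(\widehat{-})$ for all large $m$, which proves (2).

For $Z=\Omega^\infty X$ with $X$ finite, the natural map $\widehat{Z} \rightarrow \Omega^\infty X^\wedge_p$ is the $1$-connected cover, so it is inverted by $\Phi_m$ for large $m$. Consider the natural maps
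\[
X \rightarrow \prod\nolimits_{\mathscr{U}} X \leftarrow \prod\nolimits_{\mathscr{U}} \tau_{\geq -m}X \rightarrow \prod\nolimits_{\mathscr{U}} \Phi_m(\Omega^\infty X^\wedge_p).
\]
The first is a $p$-adic equivalence, because the mod $p$ homotopy groups of $X$ are finite. The second is an equivalence. The third is a $p$-adic equivalence, by Proposition \ref{prop:range}. This proves (1).
\end{proof}

\section{The logarithm}
\label{sect:log}

The logarithm is constructed first on Burnside rings, next as a map of spaces and finally as a map of spectra.

\subsection{The logarithm on Burnside rings}

\begin{nota}
\
\begin{enumerate}
\item
$\Fr(H)$ is the Frattini subgroup of the finite $p$-group $H$, so that $H/\Fr(H) \cong (\zed/p)^{d(H)}$.
\item
$\gamma_d := \prod_{i \geq d-1}(1-p^i)$. Thus $\gamma_0=\gamma_1=0$, whereas $\gamma_d \in \zed_p^\times$ for $d \geq 2$.
\item
$\log : 1+p\zed_p \rightarrow \zed_p$ is the $p$-adic logarithm. It is injective for odd $p$ and has kernel $\{\pm 1\}$ for $p=2$.
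\end{enumerate}
\end{nota}

Recall Hall's formula: $\mu(K,H)=(-1)^c p^{\binom{c}{2}}$ if $K$ contains $\Fr(H)$ and has index $p^c$, and $\mu(K,H)=0$ if $K$ does not contain $\Fr(H)$.

The integrality of (\ref{eqn:formula}) is established by counting orbits.

\begin{lem}
\label{lem:Pr}
Let $V=(\zed/p)^r$, with $r \geq 1$. There is an operation $P_r : A(G) \rightarrow A(G)$, natural for all homomorphisms of finite $p$-groups, such that $P_r(1)=0$ and
\[
\phi_H(P_r x) = p^{-r} \sum_{\alpha \in \mathrm{Hom}(H,V)} \ \sum_{W \leq V} \mu(0,W)\, \phi_{\alpha^{-1}W}(x)^{[V : W+\alpha H]}.
\]
\end{lem}

\begin{proof}
For a finite $G$-set $M$, let $P_rM$ be the $G$-set of free orbits of $V$ acting by translation on the set of functions $s : V \rightarrow M$. A free orbit has $p^r$ elements. The orbit of $s$ is fixed by $H$ if and only if there is a homomorphism $\alpha : H \rightarrow V$, necessarily unique, with
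\[
s(v+\alpha h)=h\,s(v) \quad \text{for all } v \in V,\ h \in H.
\]
For given $\alpha$, the solutions of this equation that are invariant under $W \leq V$ are the $H$-maps $V/W \rightarrow M$. The $H$-set $V/W$ has $[V:W+\alpha H]$ orbits, each with stabilizer $\alpha^{-1}W$. Möbius inversion over $W$ counts the solutions with trivial stabilizer in $V$, and gives the formula for $x=[M]$.

The formula is polynomial in the marks, the $G$-sets are dense and $A(G)$ is closed. Hence $P_r$ extends continuously to $A(G)$, and the extension is natural.
\end{proof}

\begin{prop}
\label{prop:lambda}
For $x \in U(G)$, the sequence $P_r x$ converges to an element $\lambda(x) \in A(G)$ with marks
\[
\phi_H(\lambda x) = \gamma_{d(H)} \sum_{K \leq H} \frac{\mu(K,H)}{[H:K]} \log\phi_K(x).
\]
The map $\lambda : U(G) \rightarrow A(G)$ is continuous, is natural in $G$ and satisfies $\lambda(xy)=\lambda(x)+\lambda(y)$.
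\end{prop}

\begin{proof}
Set $d=d(H)$. Fix $W \leq V$ of rank $j$ and a subgroup $K \geq \Fr(H)$ of index $p^c$ in $H$. A homomorphism $\alpha$ with $\alpha^{-1}W=K$ is a lift of an injection $H/K \rightarrow V/W$. There are $p^{jd}\prod_{i=0}^{c-1}(p^{r-j}-p^i)$ such homomorphisms, and for these $[V:W+\alpha H]=p^{r-j-c}$.

Since $P_r x=P_r x-P_r 1$, Lemma \ref{lem:Pr} shows that $\phi_H(P_r x)$ is the sum, over all such $K$ and over $0 \leq j \leq r-c$, of the terms
\[
(-1)^j p^{\binom{j}{2}+j(d-1)} \binom{r}{j}_{\!p} \cdot \frac{\prod_{i=0}^{c-1}(p^{r-j}-p^i)}{p^c} \cdot \frac{\phi_K(x)^{p^{r-j-c}}-1}{p^{r-j-c}}.
\]
Here $\binom{r}{j}_p$ is the number of rank $j$ subgroups of $V$. As $\phi_K(x) \equiv 1 \pmod p$, the last fraction is a $p$-adic integer. Each term thus has valuation at least $\binom{j}{2}-j-c$, independently of $r$, and the limit $r \rightarrow \infty$ may be taken termwise.

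In this limit, $\binom{r}{j}_p$ tends to $\prod_{i=1}^j(1-p^i)^{-1}$. The first fraction tends to $\mu(K,H)/[H:K]$, by Hall's formula, and the second tends to $\log\phi_K(x)$. The sum over $j$ is evaluated by Euler's identity
\[
\sum_{j \geq 0} \frac{(-1)^j p^{\binom{j}{2}} z^j}{(1-p)\cdots(1-p^j)} = \prod_{i \geq 0}(1-p^i z),
\]
which gives $\gamma_d$ for $z=p^{d-1}$.

The limit lies in $A(G)$, since this is closed, and it is natural because each $P_r$ is. Continuity and additivity are clear from the formula.
\end{proof}

\begin{rem}
Partial products of $\gamma_d$ are known as deflation constants in the theory of biset functors \cite{Bouc}.
\end{rem}

\begin{prop}
\label{prop:lambda_transfer}
For $G' \leq G$ and $y \in U(G')$, one has $\lambda(Ny)=\tr\,\lambda(y)$.
\end{prop}

\begin{proof}
Set $w_K := |K|\log\phi_K$ and $v_H := \sum_{K \leq H}\mu(K,H)w_K$, so that $w_K=\sum_{H \leq K}v_H$. The $K$-orbit of $gG'$ has $[K : K \cap gG'g^{-1}]$ elements, so Lemma \ref{lem:marks} gives
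\[
w_K(Ny) = \sum_{gG' \in G/G'} w_{g^{-1}Kg \cap G'}(y) = \sum_{H \leq K} \ \sum_{gG' \in (G/G')^H} v_{g^{-1}Hg}(y).
\]
By Möbius inversion,
\[
v_H(Ny) = \sum_{gG' \in (G/G')^H} v_{g^{-1}Hg}(y).
\]
Now $\phi_H \circ \lambda = \gamma_{d(H)}|H|^{-1}v_H$, and the factor $\gamma_{d(H)}|H|^{-1}$ depends only on the isomorphism type of $H$. The result follows from the formula for $\tr$ in Lemma \ref{lem:marks}.
\end{proof}

\subsection{Realizing the logarithm}

\begin{prop}
\label{prop:L}
Up to homotopy, there is a unique map $L : SF \rightarrow \Omega^\infty\sph$ that induces $\lambda$ for all finite $p$-groups. It commutes with transfers.
\end{prop}

\begin{proof}
Uniqueness follows from Lemma \ref{lem:detect}.

Let $b_m : B\Sigma_m \rightarrow SF$ classify $e_m-m+1$ and let $P$ be a Sylow $p$-subgroup of $\Sigma_m$. By naturality of $\lambda$, the class $\lambda(b_m|_P) \in \sph^0(BP)$ is a stable element in the sense of Cartan and Eilenberg. It therefore extends uniquely to $\sph^0(B\Sigma_m)$. The extension pulls back to $\lambda(b_m|_G)$ along any homomorphism $G \rightarrow \Sigma_m$, so these classes are compatible as $m$ varies. By Example \ref{exam:BPQ} and Lemma \ref{lem:compact}, they define a class $L \in \sph^0(SF)$.

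By construction, $L$ agrees with $\lambda$ on the elements $[M]-|M|+1$, for $M$ a finite $G$-set. These are dense in $U(G)$ and both operations are continuous (see Section \ref{subsect:burnside}), so $L$ induces $\lambda$.

An $n$-fold covering of $B$, together with a map from its total space to $SF$, is classified by a map $B \rightarrow (SF^n)_{h\Sigma_n}$. The failure of $L$ to commute with $n$-fold transfers is thus measured by a class in $\sph^0\big((SF^n)_{h\Sigma_n}\big)$. By Example \ref{exam:BPQ} and Lemma \ref{lem:detect}, it suffices to consider $B=BG$. A finite covering of $BG$ is a disjoint union of coverings $BG' \rightarrow BG$, so the class vanishes by Propositions \ref{prop:lambda} and \ref{prop:lambda_transfer}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:units}(1)]
Apply Theorem \ref{thm:criterion} to $L$, with $X=\slone\sph$ and $Y=\sph$.
\end{proof}

\section{The cokernel of $J$}
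\label{sect:cokJ}

This section completes the proof of Theorem \ref{THM:units}.

\subsection{Recollections on the image of $J$}

Write $C^+ := \Omega^\infty c^+$ and $C^\times := \Omega^\infty c^\times$. Translation by $1$ identifies the maps of spaces $C^+ \rightarrow \Omega^\infty_0\sph$ and $C^\times \rightarrow SF$.

Let $k=3$ if $p=2$, and let $k$ generate $(\zed/p^2)^\times$ if $p$ is odd. Let $J$ be the $p$-completion of the fibre of $\psi^k-1 : BO \rightarrow B\mathrm{Spin}$. Sullivan's splitting is used in the following form.

\begin{thm}
\label{thm:sullivan}
\cite[V.4]{May}
The $J$-homomorphism $\mathrm{Spin} \rightarrow SF$ extends along $\mathrm{Spin} \rightarrow J$ to a map $J \rightarrow SF$ such that
\begin{enumerate}
\item
the composite $J \rightarrow SF \rightarrow \Omega^\infty\slone\SK$ is bijective on $\pi_n$ for $n \geq 2$ and injective on $\pi_1$;
\item
the product map $J \times C^\times \rightarrow SF$ is an equivalence.
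\end{enumerate}
\end{thm}

\begin{rem}
In \cite{May}, the target in (1) is replaced by the fibre of $\psi^k/1 : BO_\otimes \rightarrow B\mathrm{Spin}_\otimes$. This is a covering space of $\Omega^\infty\slone\SK$, and the composite to it is an equivalence.
\end{rem}

Two facts about $K(1)$-localization are also required.

\begin{enumerate}
\item[(a)]
The functor $L_{K(1)}$ factors through $\Omega^\infty$ and is insensitive to connected covers \cite{Bousfield}. Since $c^+$ is $K(1)$-acyclic, so is $c^\times$. For a commutative ring spectrum $R$, this also gives the natural logarithm $\ell_1 : \slone R \rightarrow L_{K(1)}R$, which is a $K(1)$-localization.
\item[(b)]
For $p$-complete complex $K$-theory $KU_p$, one has $\ell_1(x)=\frac{1}{p}\log(x^p/\psi^p x)$ \cite[Theorem 1.9]{Rezk}.
\end{enumerate}

\begin{nota}
Let $I(G) \subset A(G)$ be the image of $(c^+)^0(BG)$.
\end{nota}

\begin{lem}
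\label{lem:I}
The subgroup $I(G)$ is an ideal, and there are natural identifications
\[
(c^+)^0(BG) \cong I(G), \qquad (c^\times)^0(BG) \cong 1+I(G) \subset U(G).
\]
The elements of $I(G)$ map to zero in $\SK^0(BG)$, and their marks at cyclic subgroups vanish.
\end{lem}

\begin{proof}
The map $(c^+)^0(BG) \rightarrow A(G)$ is $A(G)$-linear. It is injective because $C^\times \rightarrow SF$ has a retraction, by Theorem \ref{thm:sullivan}; translation by $1$ gives the second identification. By definition of $c^+$, the elements of $I(G)$ vanish in $\SK^0(BG)$. Hence they vanish in $KU_p^0(BG) \cong \zed_p \otimes R(G)$, where the character of $x$ at $g$ is $\phi_{\langle g \rangle}(x)$.
\end{proof}

\subsection{Signs at the prime two}

For $p=2$, the kernel of $\log$ has to be controlled. This uses the units of the Burnside ring that are defined by real representations (cf.\ \cite{tD}).

\begin{lem}
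\label{lem:signs}
Let $p=2$ and let $G$ be non-cyclic. There is an element $\delta_G \in A(G)$ with mark $2$ at $G$ and mark $0$ at every proper subgroup. Its image in $\SK^0(BG)$ is non-zero.
\end{lem}

\begin{proof}
Let $R=\mathbb{R}[G/\Fr(G)]$, which is the sum of the one-dimensional real representations $\chi$ of $G$. The automorphism $-1$ of $R$ defines a map $\beta : BG \rightarrow O$, representing $\eta R \in KO^{-1}(BG)$. Its image under the $J$-homomorphism is the class of the equivariant map $-1 : S^R \rightarrow S^R$. The mark of this class at $K$ is $(-1)^{\dim R^K}$, and $\dim R^K=[G:K\Fr(G)]$ is odd only for $K=G$. The class is therefore $1-\delta_G$, with $\delta_G$ as stated.

Let $s$ generate $H^1(S^1;\field_2)$. The virtual bundle over $S^1 \times BG$ defined by $\beta$ has total Stiefel-Whitney class
\[
\prod_\chi \frac{1+s+w_1(\chi)}{1+w_1(\chi)} = 1+s\sum_\chi \big(1+w_1(\chi)+\ldots\big).
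\]
Since $d(G) \geq 2$, the number of $\chi$ is even and $\sum_\chi w_1(\chi)=0$. Thus $w_1=w_2=0$, and $\beta$ lifts to $\mathrm{Spin}$.

Suppose that $\delta_G$ vanishes in $\SK^0(BG)$. By Theorem \ref{thm:sullivan}(1), the map $J \rightarrow \Omega^\infty\slone\SK$ is equivalent to a covering, so the composite $BG \rightarrow \mathrm{Spin} \rightarrow J$ is null. It follows that $\eta R$ lies in the image of $\psi^3-1$ on $KO^{-1}(BG)$.

By the completion theorem \cite{AS}, multiplication by $\eta$ identifies $KO^{-1}(BG)$ with the $\field_2$-vector space on the irreducible real representations of $G$ of real type. The operation $\psi^3$ commutes with multiplication by $\eta$. It permutes this basis, by Galois conjugation, and it fixes the trivial representation. Hence the coefficient of the trivial representation vanishes on the image of $\psi^3-1$. This coefficient is $1$ for $R$, which is a contradiction.
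\end{proof}

\subsection{The equivalence}

The composite $c^\times \rightarrow \slone\sph \stackrel{\ell}{\rightarrow} \sph \rightarrow \SK$ is null, since $c^\times$ is $K(1)$-acyclic. Hence $\ell$ restricts to a map $c^\times \rightarrow c^+$. Fix any such restriction. By Lemma \ref{lem:I}, its effect on the cohomology of $BG$ is $\lambda : 1+I(G) \rightarrow I(G)$.

\begin{prop}
\label{prop:bijective}
The homomorphism $\lambda : 1+I(G) \rightarrow I(G)$ is bijective for every finite $p$-group $G$.
\end{prop}

\begin{proof}
Suppose that $u \in 1+I(G)$ satisfies $\lambda(u)=0$ and $u \neq 1$. Let $H$ be minimal with $\phi_H(u) \neq 1$. It is non-cyclic, by Lemma \ref{lem:I}, so $\gamma_{d(H)}$ is a unit. By minimality,
\[
0=\phi_H(\lambda u)=\gamma_{d(H)}\log\phi_H(u).
\]
Thus $p=2$ and $\phi_H(u)=-1$. The restriction of $u$ to $H$ is then $1-\delta_H$, so $\delta_H \in I(H)$. This contradicts Lemmas \ref{lem:I} and \ref{lem:signs}. Hence $\lambda$ is injective.

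The ring $\rat \otimes A(G)$ is a product of copies of $\rat_p$, so its ideal $\rat \otimes I(G)$ is a coordinate subspace $\rat_p^{\mathscr{N}}$. Here $\mathscr{N}$ is a set of conjugacy classes of non-cyclic subgroups, and $I(G)$ is compact and open in $\rat_p^{\mathscr{N}}$.

Consider the injective, $p$-adic analytic self-map $x \mapsto \lambda(1+x)$ of $I(G)$. Order $\mathscr{N}$ by the size of the subgroups. By Proposition \ref{prop:lambda}, the Jacobian matrix is triangular, with diagonal entries $\gamma_{d(H)}/(1+\phi_H(x))$, which are $p$-adic units. By the change of variables formula, the image has the same Haar measure as $I(G)$. Being a closed subgroup, it is equal to $I(G)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:units}(2)]
The spectra $c^\times$ and $c^+$ have finite $p$-groups as homotopy groups. By Proposition \ref{prop:bijective} and Lemma \ref{lem:detect}, the map $[Z,C^\times] \rightarrow [Z,C^+]$ is bijective for $Z=SF$, and hence for every retract $Z$ of $SF$. Both $C^\times$ and $C^+$ are such retracts, by Theorem \ref{thm:sullivan}. The Yoneda lemma shows that $C^\times \rightarrow C^+$ is a homotopy equivalence. Since the spectra are connective, $c^\times \rightarrow c^+$ is an equivalence.
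\end{proof}

\subsection{The pullback square}

\begin{prop}
\label{prop:epsilon}
The composite $\slone\sph \stackrel{\ell}{\rightarrow} \sph \rightarrow \SK$ is homotopic to $\epsilon\cdot\ell_1$.
\end{prop}

\begin{proof}
Since $\ell_1 : \slone\sph \rightarrow \SK$ is a $K(1)$-localization, the composite is $a\cdot\ell_1$ for some $a \in \pi_0\SK$. This group is $\zed_p$ for odd $p$ and $\zed_2 \oplus \zed/2$ for $p=2$. In both cases, the kernel of the map to $\pi_0KU_p$ is $\{0,\epsilon\}$.

Take $G=\zed/p$ and $x=1+p[G]-p^2 \in U(G)$. Then $\lambda(x)=0$, because $\gamma_0=\gamma_1=0$. On the other hand, by (b), the image of $\ell_1(x)$ in $KU_p^0(BG)$ has character $\log(1-p^2) \neq 0$ at a generator of $G$. Hence $a \in \{0,\epsilon\}$, which settles the case of odd $p$.

For $p=2$, take $G=(\zed/2)^2$ and $x=[G]-3$. The marks of $x$ are $1$ at the trivial subgroup and $-3$ elsewhere. The only non-zero mark of $\lambda(x)$ is
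\[
\phi_G(\lambda x)=\gamma_2\Big(1-\frac{3}{2}\Big)\log(-3),
\]
which has $2$-adic valuation one. Thus $\lambda(x)$ is a unit multiple of $\delta_G$. By Lemma \ref{lem:signs}, it is non-zero in $\SK^0(BG)$, so $a \neq 0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:units}(3) and (4)]
The square commutes up to homotopy, by Proposition \ref{prop:epsilon} and the naturality of $\ell_1$. A choice of homotopy gives a map $F^\times \rightarrow F^+$ between the vertical fibres. The induced map $c^\times \rightarrow c^+$ is a restriction of $\ell$, hence an equivalence, by (2). Moreover, $\pi_1F^\times=0$, since $\pi_n\sph \rightarrow \pi_n\SK$ is surjective for $n=2$ and injective for $n=1$. The five lemma gives (3).

For odd $p$, one has $\epsilon=0$ and $\pi_1\sph=\pi_1\SK=0$, so (3) gives
\[
\slone\sph \simeq \slone\SK \vee c^+.
\]
By (b), $\ell_1$ acts on $\pi_{2i}KU_p$ as multiplication by $1-p^{i-1}$, which is a unit for $i \geq 2$. The positive homotopy groups of $\SK$ are the cokernels of $\psi^k-1$ on $\pi_{2i}KU_p$, for $i$ a positive multiple of $p-1$. By naturality, $\ell_1 : \slone\SK \rightarrow \tau_{\geq 1}\SK$ is an equivalence, which proves (4).
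\end{proof}

\section{Examples}

The first two examples apply Theorem \ref{THM:units} at an odd prime. Write $j := \tau_{\geq 0}\SK$, so that $c^+$ is the fibre of $\sph \rightarrow j$.

\subsection{The cohomology of the spectrum of units}
\label{subsect:cohomology}

Theorem \ref{THM:units}(4) gives an isomorphism of modules over the mod $p$ Steenrod algebra
\[
H^*(\slone\sph;\field_p) \cong H^*(\tau_{\geq 1}j;\field_p) \oplus \Sigma^{-1}H^{>0}(j;\field_p).
\]
With $q=2(p-1)$, there is a short exact sequence \cite[Section 5]{Rognes}
\[
0 \rightarrow \cala/\!/\cala(1) \rightarrow H^*(j;\field_p) \rightarrow \Sigma^{pq-1}\cala/\!/\cala(1) \rightarrow 0.
\]
Let $a(z)$ and $b(z)$ be the Hilbert series of $\cala/\cala\beta$ and $\cala/\!/\cala(1)$ respectively. The two summands above have series $z^{-1}(a-b)+z^{pq-1}b$ and $z^{-1}(b-1)+z^{pq-2}b$. Hence $H^*(\slone\sph;\field_p)$ has Hilbert series
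\[
z^{-1}\big(a(z)-1\big)+z^{pq-2}(1+z)\,b(z).
\]
The first term is the series of $\tau_{\geq 1}\sph$. The second measures the difference between the two deloopings of the space $SF \simeq \Omega^\infty_0\sph$.

\subsection{Maps into the units}

Let $E$ be a connective spectrum with $F(E,\sph) \simeq 0$. Then $\Map(E,c^+) \simeq \Omega\Map(E,\SK)$, so that
\[
\Map(E,\slone\sph) \simeq \Map(E,\tau_{\geq 1}\SK) \times \Omega\Map(E,\SK).
\]
Only the $K(1)$-local sphere appears on the right. This should be compared with Carmeli's results \cite{Carmeli2}.

\subsection{The rôle of finiteness}

Theorem \ref{THM:transfer} fails for Eilenberg-MacLane targets: for $p=2$, the essential map $Sq^2 : H\field_2 \rightarrow \Sigma^2H\field_2$ is null on infinite loop spaces.

Likewise, no functor as in Theorem \ref{THM:functor} can recover all suspension spectra of finite type. By the Kahn-Priddy theorem \cite{KP}, $\Omega^\infty_0\sph$ is a retract of $(QB\Sigma_p)^\wedge_p$. Thus $\sph$ is a retract of $\Phi\big((QB\Sigma_p)^\wedge_p\big)$, which therefore cannot be the connected spectrum $(\Sigma^\infty B\Sigma_p)^\wedge_p$.

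\end{document}
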